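# Lorentzian Alexandrov spaces: manifold structure, volume, and the timelike curvature-dimension condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a regular, globally hyperbolic Lorentzian length space of finite topological dimension $n$, with timelike curvature bounded below by $K$ in the sense of triangle comparison. We prove that an open dense subset of $X$ is a Lipschitz $n$-manifold, that $X$ is infinitesimally Minkowskian almost everywhere, and that $X$ carries a canonical volume measure. We then prove that, with this measure, $X$ satisfies the Cavalletti–Mondino condition $\mathsf{TCD}^e_{\mathsf p}(-(n-1)K,n)$. These are Lorentzian counterparts of the theorems of Burago–Gromov–Perelman and Petrunin.

## 1. Introduction

Synthetic Lorentzian geometry has two kinds of lower curvature bound: the sectional bounds of Kunzinger–Sämann [KS], defined by triangle comparison, and the Ricci bounds of Cavalletti–Mondino [CM], defined by optimal transport. In positive signature, two fundamental results connect the corresponding theories. A finite-dimensional Alexandrov space is almost everywhere a Riemannian manifold [BGP, OS], and its volume satisfies the curvature-dimension condition [Pe, ZZ]. We prove both in Lorentzian signature.

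**Previous results.** Angles, angle comparison and first variation were developed by Barrera–Montes de Oca–Solis [BMS] and Beran–Sämann [BS]; see also [BKR]. The main later results under lower sectional bounds are the splitting [BORS], Bonnet–Myers [BNR] and globalization [BHNR] theorems. Tangent cones have been studied under upper bounds [BR].

Sectional bounds imply synthetic Ricci bounds on smooth spacetimes, by [BKOR] and [Mc, MoS]. For warped products over nonbranching CD spaces, the weaker measure contraction property is known [CKS, Ke]. The curvature-dimension condition is known when the fibre is a Ricci limit space [Ke]. In these cases the dimension and the measure are given in advance. To my knowledge, no manifold theorem and no Ricci bound, not even measure contraction, was known for general spaces with a lower timelike curvature bound.

**Setting.** Throughout, $X$ is a connected, globally hyperbolic Lorentzian length space with time separation $\tau$. As in [BHNR], we assume it is regular: maximal curves between chronologically related points are timelike. We assume that $X$ has *timelike curvature bounded below by $K$* in the local sense of [KS, BMS]. That is, $\tau(y,z)\le\bar\tau(\bar y,\bar z)$ for points on the sides of small timelike triangles and their comparison points in the model plane of curvature $K$. The model for $K>0$ is de Sitter space. On a smooth spacetime the bound therefore gives $\mathrm{Ric}(v,v)\ge-(n-1)K$ for unit timelike $v$.

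For a time-oriented form $Q$ of signature $(+,-,\dots,-)$, put $|\xi|_Q=\sqrt{Q(\xi)}$ on the closed future cone and $|\xi|_Q=0$ elsewhere. Let $\omega_n$ be the volume of a diamond of unit height in $n$-dimensional Minkowski space.

**Theorem A (structure).** *Suppose $X$ has finite topological dimension $n$.*

1. *The null distances $\rho$ of the local time functions $\tau(p,\cdot)$, defined in §3, induce the topology and are locally bi-Lipschitz equivalent. Their Hausdorff measures $\mathcal H^n$ are locally finite and positive on nonempty open sets.*
2. *For $\mathcal H^n$-almost every $x$ there are $p_1,\dots,p_n\ll x$ such that $F=(\tau(p_i,\cdot))_i$ maps a neighbourhood of $x$ bi-Lipschitz onto an open subset of $\mathbb R^n$. Moreover, for a Lorentzian form $Q_x$,*
$$\tau(y,z)=|F(z)-F(y)|_{Q_x}+o(\rho(y,z))\qquad(y,z\to x).$$
*In particular, an open dense set of full measure is a Lipschitz $n$-manifold.*
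3. *There is a unique Radon measure $\mathfrak m$, absolutely continuous with respect to $\mathcal H^n$, such that*
$$\mathfrak m\big(I(\alpha(r),\beta(r))\big)\sim\omega_n\,\tau(\alpha(r),\beta(r))^n\qquad(r\to0)$$
*for almost every $x$ and all past and future geodesics $\alpha,\beta$ from $x$. It has full support.*

Put $\kappa=(n-1)K/n$. Let $\mathfrak s$ solve $\mathfrak s''=\kappa\mathfrak s$ with $\mathfrak s(0)=0$, $\mathfrak s'(0)=1$, and put $\sigma^{(t)}(L)=\mathfrak s(tL)/\mathfrak s(L)$.

**Theorem B (sectional bounds imply Ricci bounds).** *Let $X,n,\mathfrak m$ be as in Theorem A and let $0<\mathsf p<1$. Let $\mu_i=\varrho_i\mathfrak m$, $i=0,1$, be probability measures. Let $\pi$ be a coupling concentrated on $\{x\ll y\}$ that maximizes $\int\tau^{\mathsf p}$ among causal couplings, with finite value.*

*Then $\pi$ lifts to a measure $\Pi$ on constant-speed timelike geodesics $\gamma:[0,1]\to X$ whose marginals $\mu_t=\varrho_t\mathfrak m$ are absolutely continuous. For each $t$ and $\Pi$-almost every $\gamma$, with $L=\tau(\gamma_0,\gamma_1)$,*
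$$\varrho_t(\gamma_t)^{-1/n}\ge\sigma^{(1-t)}(L)\,\varrho_0(\gamma_0)^{-1/n}+\sigma^{(t)}(L)\,\varrho_1(\gamma_1)^{-1/n}.\tag{1.1}$$
*Consequently $(X,\mathfrak m)$ satisfies $\mathsf{TCD}^e_{\mathsf p}(-(n-1)K,n)$.*

Both constants are sharp, as the space forms show. The hypotheses are invariant under time reversal and imply timelike nonbranching. So the Brunn–Minkowski, Bishop–Gromov and Hawking singularity theorems of [CM] become available from triangle comparison and finite dimension. We do not claim that $\mathfrak m$ equals the McCann–Sämann measure [MS], whose definition also uses nearly null diamonds.

**Method.** We first show that time separation functions have comparable increments, uniformly up to the light cone. This replaces the missing spacelike distance. The form $Q_x$ is the inverse of a maximal invertible matrix of hyperbolic cosines of angles. Here we adapt strainers [BGP], Plaut's Baire category argument [Pl], and the use of gradient flows in dimension theory [PP].

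Petrunin's proof relies on parallel transport and second-order calculus, which are unavailable here. Instead, we derive an integral inequality for the first derivatives of the transport maps. It forces the regularity in time that is needed for the Riccati inequality.

## 2. Angles

We use the following standard facts [KS]. The space $X$ is locally compact and separable, and $\tau$ is finite and continuous. Every point has nonempty chronological past and future, and arbitrarily small causally convex neighbourhoods. Any $x\ll y$ are joined by a *geodesic*, meaning a continuous curve with $\tau(\gamma(s),\gamma(t))=t-s$ for $s\le t$.

We write $[xy]$ for any geodesic from $x$ to $y$, in either time direction, and $|xy|=\tau(x,y)+\tau(y,x)$. Two points are *related* if $|xy|>0$. Time-reversed statements are used without comment.

An open set is *admissible* if it is causally convex, has compact closure in a comparison neighbourhood, and satisfies $\tau\le1$ and $|K|\tau^2\le1$. In this section all configurations lie in an admissible set.

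Let $\operatorname{sn}''=K\operatorname{sn}$, $\operatorname{sn}0=0$, $\operatorname{sn}'0=1$. Put $\operatorname{cs}=\operatorname{sn}'$, $\operatorname{ct}=\operatorname{cs}/\operatorname{sn}$ and $\operatorname{md}t=\int_0^t\operatorname{sn}$. Let $\varphi$ be a primitive of $1/\operatorname{sn}$.

Given a geodesic $\gamma$, a point $y$ and $w\in\mathbb R$, set $k(s)=\operatorname{md}(s-w)-\operatorname{md}|\gamma(s)y|$. The curvature bound gives
$$\operatorname{sn}(s_3-s_1)\,k(s_2)\ge\operatorname{sn}(s_3-s_2)\,k(s_1)+\operatorname{sn}(s_2-s_1)\,k(s_3)\tag{C}$$
for $s_1<s_2<s_3$ in the closure of $\{s:|\gamma(s)y|>0\}$. Indeed, apply comparison to the triangle $\gamma(s_1),\gamma(s_3),y$. In the model, both terms of $k$ are restrictions of solutions of $f''=1+Kf$.

For pairwise related $x,y,z$, with $a=|xy|$, $b=|xz|$ and $c=|yz|$, the comparison angle is given by
$$\cosh\tilde\angle_x(y,z)=1+\frac{\operatorname{md}c-\operatorname{md}(a+b)}{\operatorname{sn}a\operatorname{sn}b}\quad\text{or}\quad1+\frac{\operatorname{md}(a-b)-\operatorname{md}c}{\operatorname{sn}a\operatorname{sn}b}.\tag{2.1}$$
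The first formula applies when $x$ is chronologically between $y$ and $z$, and the second otherwise. In the second case $\tilde\angle_x(y,z)<|\varphi(a)-\varphi(b)|$, with equality in the limit $c\to0$.

Let $p\ll y\ll z$, $\ell=\tau(y,z)$ and $\Delta=\tau(p,z)-\tau(p,y)\ge\ell$. The mean value theorem in (2.1) gives
$$\cosh\tilde\angle_y(p,z),\ \ \cosh\tilde\angle_z(p,y)=\frac\Delta\ell\,e^{O(\Delta/\tau(p,y))}.\tag{2.2}$$

Most of the next lemma is known [KS, BMS, BS]. We prove the form we need.

**Lemma 1.** *Let $\alpha,\beta,\gamma$ be geodesics from $x$.*

*(a) The limit $\angle(\alpha,\beta)$ of $\tilde\angle_x(\alpha(s),\beta(t))$, as $s,t\to0$ through related pairs, exists. It is the supremum of these comparison angles if $\alpha,\beta$ have the same time orientation, and the infimum otherwise. If $\beta,\beta'$ are the two halves of a geodesic through $x$ and $\alpha$ is oriented like $\beta$, then $\angle(\alpha,\beta)\le\angle(\alpha,\beta')$.*

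*(b) Let $\alpha,\beta$ be future directed. Then $\alpha(s')\ll\beta(t')$ if $\varphi(t')-\varphi(s')>\angle(\alpha,\beta)$. The same holds if $\varphi(t')-\varphi(s')\ge\varphi(t)-\varphi(s)$ for some $s>0$ and $t\le t'$ with $\alpha(s)\ll\beta(t)$.*

*(c) If $\alpha,\gamma$ have the same orientation, then $\angle(\alpha,\gamma)\le\angle(\alpha,\beta)+\angle(\beta,\gamma)$, whatever the orientation of $\beta$.*

*(d) Equally oriented geodesics with angle zero coincide on their common domain. Geodesics do not branch. A geodesic that extends beyond one endpoint is the only geodesic between its endpoints.*

*Proof.* (a) Let $\eta$ be a future geodesic with $\eta(0)=x\ll y$, and take $w=\tau(x,y)$. Then $k(0)=0$, and for either sign of $s$,
$$\cosh\tilde\angle_x(y,\eta(s))=1+\frac{k(s)}{\operatorname{sn}w\operatorname{sn}s}.$$
By (C) this is nonincreasing in $s\neq0$. This gives monotonicity in each variable, and also the last assertion. If $(s,t)\le(s',t')$ are both related pairs, then so is $(s,t')$ or $(s',t)$. Joint monotonicity follows.

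(b) Otherwise $\{u:\alpha(u)\ll\beta(t')\}=[0,s_*)$ with $s_*\le s'$. As $u\uparrow s_*$,
$$\tilde\angle_x(\alpha(u),\beta(t'))\to\varphi(t')-\varphi(s_*)\ge\varphi(t')-\varphi(s').$$
By (a) this limit is at most $\angle(\alpha,\beta)$. In the second case it is at most $\tilde\angle_x(\alpha(s),\beta(t))<\varphi(t)-\varphi(s)$. Either way we have a contradiction.

(c) First let all three geodesics be future directed. For small $t$ write $\{u:\alpha(u)\ll\gamma(t)\}=[0,s_*)$. By (b) and transitivity of $\ll$,
$$\varphi(t)-\varphi(s_*)\le\angle(\alpha,\beta)+\angle(\beta,\gamma).$$
The left side is a limit of comparison angles, and tends to $\angle(\alpha,\gamma)$ as $t\to0$.

Now let $\beta$ be past directed. Take related points $a\in\alpha$, $c\in\gamma$, and $b\ll w\ll x$ on $\beta$. By (a) and the first case,
$$\tilde\angle_w(a,c)\le\angle([wa],[wx])+\angle([wx],[wc])\le\tilde\angle_w(a,b)+\tilde\angle_w(b,c).$$
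Let $w\to x$, and then $a,b,c\to x$.

(d) If the angle is zero, (b) gives $\alpha(s-\varepsilon)\ll\beta(s)\ll\alpha(s+\varepsilon)$ for all small $\varepsilon>0$. Hence $\alpha(s)=\beta(s)$. Two continuations of one geodesic have angle zero by (c). The last assertion follows by concatenation. ∎

If two points are joined by only one geodesic, then geodesics whose endpoints tend to them converge to it pointwise. This follows from compactness and continuity of $\tau$.

We abbreviate $\angle(\sigma,[yp])$ to $\angle_y(\sigma,p)$, and similarly for other angles.

**Lemma 2.** *Let $p\ll y\ll z\ll q$, $\sigma=[yz]$ and $\ell=\tau(y,z)$. Put $\Delta_p=\tau(p,z)-\tau(p,y)$ and $\Delta_q=\tau(y,q)-\tau(z,q)$. Suppose $\tilde\angle_y(p,q),\tilde\angle_z(p,q)\le\theta$. Then the six numbers*
$$\Delta_p/\ell,\quad\Delta_q/\ell,\quad\cosh\angle_w(\sigma,a)\quad(w\in\{y,z\},\ a\in\{p,q\})$$
*agree up to a factor $\exp\big(2\theta+O(\Delta_p/\tau(p,y)+\Delta_q/\tau(z,q))\big)$.*

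*Proof.* Write $\lesssim$ for inequality up to the error factors in (2.2). Lemma 1(a),(c) and (2.2) give the closed chain
$$\begin{aligned}\cosh\angle_y(\sigma,p)&\lesssim\Delta_p/\ell\lesssim\cosh\angle_z(\sigma,p)\le e^\theta\cosh\angle_z(\sigma,q)\\&\lesssim e^\theta\Delta_q/\ell\lesssim e^\theta\cosh\angle_y(\sigma,q)\le e^{2\theta}\cosh\angle_y(\sigma,p).\qquad∎\end{aligned}$$

We also need a first variation inequality. Let $\alpha,\beta$ be future geodesics run at speeds $a,b$, with $\alpha(0)\ll\beta(0)$ joined by $\eta$. The lower right Dini derivative at $0$ satisfies
$$D_+\,\tau(\alpha(t),\beta(t))\ge b\cosh\angle(\beta,\eta)-a\cosh\angle(\alpha,\eta).\tag{2.3}$$
To see this, apply the reverse triangle inequality through an interior point of $\eta$, and use (2.2) and Lemma 1(a) on each term.

## 3. A Lipschitz structure

A *box* is a diamond $V=I(v,v')$ together with points $p\ll v\ll v'\ll q$ of an admissible set. Boxes form a basis of the topology. Put $T=\tau(p,\cdot)$.

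The *slope* of a function $f$ on a geodesic with ends $y\ll z$ is $(f(z)-f(y))/\tau(y,z)$. The *boost* $B(\sigma)\ge1$ is the slope of $T$ on $\sigma$.

The factor in Lemma 2 is bounded on $V$. Thus $B(\sigma)$ is comparable to $\cosh\angle(\sigma,p)$ at either end of $\sigma$, and hence to the boost of every subsegment. Comparing with $-\tau(\cdot,q)$ gives:

**(3.1)** For $a\in V$ and $c>0$, the increments of $T$ and $\tau(a,\cdot)$ on chronological pairs in $V\cap\{\tau(a,\cdot)\ge c\}$ are comparable, uniformly in $a$.

Likewise, the time functions of two boxes have comparable increments near a common point. For this, compare both with $-\tau(\cdot,q')$, where $q'$ lies slightly in its future.

Following [SV], define the null distance on $V$ by
$$\rho(y,z)=\inf\sum_i|T(x_{i+1})-T(x_i)|,$$
the infimum being over finite chains in $V$ from $y$ to $z$ whose consecutive points are related. Any two points of $V$ have a common chronological predecessor in $V$, so $\rho$ is bounded. For $y\ll z$ we have $\rho(y,z)=T(z)-T(y)$.

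**Lemma 3 (cone lemma).** *There is $C=C(V)$ with the following property. If $\gamma:[0,s]\to V$ is a future geodesic, $y\in V$ and $C\,B(\gamma)\,\rho(y,\gamma(0))<s$, then $y\ll\gamma(s)$.*

*Proof.* We claim that if $z\ll z'$ in $V$, $z\ll\gamma(s_0)$ and
$$s_1:=s_0+CB(\gamma)(T(z')-T(z))\le s,$$
then $z'\ll\gamma(s_1)$.

Let $\sigma=[zz']$, $b=CB(\gamma)B(\sigma)$ and $f(t)=\tau(\sigma(t),\gamma(s_0+bt))$. Where $f>0$, join the two points by a geodesic $\eta$. Lemma 1(c) gives
$$\angle(\sigma,\eta)\le\angle(\sigma,p)+\angle(p,\eta),\qquad\angle(\eta,p)\le\angle(\eta,\gamma)+\angle(\gamma,p)$$
at the past and future ends of $\eta$, respectively. Since $\cosh(u+v)\le2\cosh u\cosh v$, (2.3) yields
$$D_+f\ge\frac{b\,B(\eta)}{C_1B(\gamma)}-C_1B(\sigma)B(\eta),\qquad C_1=C_1(V).$$
This is positive for $C>C_1^2$. So $f$ stays positive, proving the claim.

Now start from $\gamma(0)\ll\gamma(s_0)$ with $s_0$ small, and follow an almost optimal chain from $\gamma(0)$ to $y$. Past steps preserve the relation, and the claim handles future steps. ∎

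By Lemma 3 and its time reverse, every diamond $I(z^-,z^+)$ about $z$, with $z^\pm\in V$, contains a $\rho$-ball about $z$. Its $\rho$-diameter is at most $2(T(z^+)-T(z^-))$. Hence $\rho$ is a metric inducing the topology.

For nearby $y\ne z$, the point $w\in[yp]$ with $|wy|=2C\rho(y,z)$ precedes both $y$ and $z$. Both $T(y)-T(w)$ and $T(z)-T(w)$ are $O(\rho(y,z))$. By comparability of increments:

* $\tau(a,\cdot)$ is locally Lipschitz on $V\cap I^+(a)$, locally uniformly in $a\in V$;
* the metrics of two boxes are locally bi-Lipschitz equivalent.

From now on $\rho$ denotes the metric of any box around the points under discussion.

**Lemma 4.** *Let $x\in V$, let $W\subset V\cap I^+(x)$ be compact, and let $0<\lambda_0<1$. There is $C$ such that all geodesics $\alpha,\beta$ from $x$ to points $y,z\in W$, of lengths $a,b$, satisfy*
$$\rho(y,z)\le C\big(|a-b|+\angle(\alpha,\beta)\big),\qquad\rho(y,z)\le C\rho(\alpha(\lambda a),\beta(\lambda b))\quad(\lambda_0\le\lambda\le1).$$

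*Proof.* Let $\varepsilon$ be any number larger than the quantity multiplying $C$. We may assume it is small. In the second case, $|a-b|\le C_1\varepsilon$ by the Lipschitz property, and $\alpha(\lambda a-C_1\varepsilon)\ll\beta(\lambda b)$ by Lemma 3. In both cases Lemma 1(b) now gives $w:=\alpha(a-C_2\varepsilon)\ll z$. The increments of $\tau(x,\cdot)$ from $w$ to $y$ and from $w$ to $z$ are $O(\varepsilon)$. Apply (3.1). ∎

## 4. Charts

In this section all points of a configuration lie in one box.

Call $x$ *straight for* $a\ll x$ if $\inf_{b\gg x}\tilde\angle_x(a,b)=0$. The points straight for $a$ form a $G_\delta$ set. It is dense in the future of $a$, since it contains the interior points of geodesics from $a$. By Baire's theorem, the points straight for finitely many given points are dense in their common future.

Let $x$ be straight for $p_1,\dots,p_k$. By Lemma 1(c),(d), each $[xp_i]$ is unique. Define the *Gram matrix* and the coordinate map by
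$$A_{ij}=A_{ij}(x)=\cosh\angle_x(p_i,p_j),\qquad F=(\tau(p_i,\cdot))_{i=1}^k.$$
Let $\operatorname{vel}\sigma\in\mathbb R^k$ be the slope of $F$ on a geodesic $\sigma$.

**Lemma 5.** *For geodesics $\sigma$ with ends $y\ll z$, the following hold as $y,z\to x$.*

*(a) $(\operatorname{vel}\sigma)_i=(1+o(1))\cosh\angle_z(\sigma,p_i)$. Also $(\operatorname{vel}\sigma')_i=(1+o(1))(\operatorname{vel}\sigma)_i$, uniformly over subsegments $\sigma'$.*

*(b) $\cosh\angle_z(p_i,p_j)\to A_{ij}$, for any choice of geodesics.*

*(c) If $(\operatorname{vel}\sigma)_i\to1$, then $\operatorname{vel}\sigma\to Ae_i$.*

*Proof.* (a) Apply Lemma 2 to $p_i$ and a point $b$ with $\tilde\angle_x(p_i,b)$ small. For subsegments, move one endpoint at a time.

(b) By (a), $\cosh\angle_z(p_i,p_j)$ is approximated arbitrarily well by the slope of $F_i$ on a terminal piece of $[p_jz]$ of fixed small length. That slope is continuous at $z=x$, by uniqueness of $[p_jx]$.

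(c) By (a), $\angle_z(\sigma,p_i)\to0$. Use Lemma 1(c), then (a) and (b). ∎

**Lemma 6 (flows).** *Fix $i$ and $\delta>0$. There are a neighbourhood $N$ of $x$, a number $r>0$ and a continuous map $\Phi:[0,r]\times N\to X$ such that*
$$\rho(\Phi_ty,y)\le Ct,\qquad|F(\Phi_ty)-F(y)-tAe_i|\le\delta t.$$

*Proof.* We work in a small diamond $U$ about $x$. By (C) and $\operatorname{cs}>0$, the function
$$f=\operatorname{md}\tau(p_i,\cdot)\,/\operatorname{sn}\tau(p_i,x)$$
is convex along geodesics. Let $g(y)$ be the infimum of its slopes on future geodesics from $y$. By convexity this does not depend on $U$. Slopes of $F_i$ are at least $1$. Together with Lemma 2 and straightness, this gives $g(y)\to1$ as $y\to x$.

*Approximate flow lines.* An *$\varepsilon$-step* from $y$ is a future geodesic in $U$ on which $f$ has slope at most $g(y)+\varepsilon$, run at speed $g(y)$. Take $U$ and $\varepsilon$ small. By Lemma 5, all difference quotients of $F$ along a step are within $\delta$ of $Ae_i$. By (3.1), steps are uniformly $\rho$-Lipschitz.

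Starting near $x$, concatenate steps by transfinite recursion, taking limits at limit stages. For a fixed small $r$ this produces curves $[0,r]\to U$, which we call *$\varepsilon$-curves*. They obey the two asserted estimates. All but countably many times are interior to a step.

*A slope estimate.* Let $y'$ be interior to a step from $y$. Let $\sigma$ be a geodesic from $y'$ in $U$ of length at least a fixed $\ell_0>0$, and let $S$ be the slope of $f$ on it. Let $\omega$ be the angle between $\sigma$ and the past half of the step. We claim that, uniformly as $\varepsilon\to0$,
$$\begin{aligned}S&\ge g(y)\cosh\omega-o(1)&&\text{if $\sigma$ is future directed},\\S&\le g(y)\cosh\omega+o(1)&&\text{if $\sigma$ is past directed}.\end{aligned}\tag{4.1}$$
Put $t=\tau(y,y')$, $s=\sqrt\varepsilon\,t$, $z=\sigma(s)$ and $\Delta=|\tau(y,z)-t|$. We have
$$f(y')-f(y)\le(g(y)+\varepsilon)t,\qquad f(z)-f(y)\ge g(y)\tau(y,z)\ \text{ if }y\ll z.$$

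If $\sigma$ is future directed, convexity gives $S\ge g(y)\Delta/s-\sqrt\varepsilon$. Since $S$ is bounded, $\Delta=O(s)$. Then (2.2) and Lemma 1(a) give $\Delta/s\ge\cosh\omega-o(1)$.

If $\sigma$ is past directed, then $\omega$ is bounded, by Lemma 1(c) and the bounds on the two boosts. Lemma 1(b) gives $y\ll z$ for small $\varepsilon$. Since $\tilde\angle_{y'}(y,z)\le\omega$, (2.1) gives $\Delta=O(s)$, and then (2.2) gives $\Delta/s\le\cosh\omega+o(1)$. Convexity gives $S\le g(y)\Delta/s+\sqrt\varepsilon$. This proves (4.1).

*Passing to the limit.* Let $c,c'$ be $\varepsilon$-curves and $h>0$. Suppose $\tau(c(t),c'(t+h))\ge\ell_0$ and both points are interior to steps. In (2.3) we may replace the future halves of both steps by their past halves, by Lemma 1(a). Applying (4.1) at both ends of the connecting geodesic gives
$$D_+\,\tau(c(t),c'(t+h))\ge S-S-o(1)=-o(1).$$
Countably many exceptional times do not affect the resulting mean value inequality.

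Call a uniform limit of $\varepsilon$-curves, with $\varepsilon\to0$, a *flow line*. By Arzelà–Ascoli, flow lines start at every point near $x$. For two flow lines, we have shown that $c(0)\ll c'(h)$ implies $c(t)\ll c'(t+h)$. Also $\tau(c(0),c(h))\ge h/2$, since $g\ge1/2$ on $U$.

Thus $c(0)=c'(0)$ implies $c(t-h)\ll c'(t)\ll c(t+h)$ for all small $h$, and so $c=c'$. Uniform limits of flow lines are flow lines. Uniqueness therefore gives continuous dependence on the initial point. ∎

**Proposition 7.** *If $A$ is invertible, then $F$ is open near $x$, and $\dim X\ge k$.*

*Proof.* Put $\hat F=A^{-1}F$, and take the flows $\Phi^1,\dots,\Phi^k$ with $\delta$ small. Given $y_0$ near $x$ and small $r$, move from $y_0$ towards $p_1,\dots,p_k$ in turn, for length $r/2$ each. Call the result $y$. The map
$$\Psi(t)=\Phi^1_{t_1+r/2}\circ\dots\circ\Phi^k_{t_k+r/2}(y),\qquad t\in[-r/2,r/2]^k,$$
is continuous and has image in the ball $B_\rho(y_0,Cr)$. By Lemmas 5(c) and 6,
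$$|\hat F(\Psi(t))-\hat F(y_0)-t|_\infty\le r/4.$$
By Brouwer's theorem, every continuous map within $r/8$ of $\hat F$ sends this ball onto a set containing the cube of radius $r/8$ about $\hat F(y_0)$. So $\hat F$ is open near $x$ and has a stable value. The latter implies $\dim X\ge k$ [HW, Theorem VI.1]. ∎

Assume from now on that $\dim X<\infty$. **Let $n$ be the largest size of an invertible Gram matrix in $X$.** Then $1\le n\le\dim X$, and §5 will show that $n=\dim X$. Call a point *regular* if it has an invertible Gram matrix of size $n$.

**Proposition 8.** *Let $x$ be regular, with $A$ and $F$ as above. The form $Q=A^{-1}$ is Lorentzian, with future cone $\mathcal C=\{Q\ge0,\ \xi_1\ge0\}$. The map $F$ is bi-Lipschitz from a neighbourhood of $x$ onto an open set. As $y,z\to x$, with $\xi=F(z)-F(y)$,*
$$\tau(y,z)=|\xi|_Q+o(|\xi|),\qquad\text{and}\qquad\operatorname{dist}(\xi,\mathcal C)=o(|\xi|)\ \text{ if }y\ll z.\tag{4.2}$$

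*Proof.* Let $y\ll z$, and suppose first that $z$ is straight for $p_1,\dots,p_n,y$. The Gram matrix of these $n+1$ points is singular, while $A(z)$ is close to $A$. Hence its Schur complement vanishes:
$$b^{\mathsf T}A(z)^{-1}b=1,\qquad b_i=\cosh\angle_z(y,p_i).$$
By Lemma 5, $\tau(y,z)\,b=\xi+o(|\xi|)$. Therefore
$$\tau(y,z)^2=Q(\xi)+o(|\xi|^2)\qquad(y\ll z).\tag{4.3}$$
By density and continuity, this holds for all chronological pairs near $x$. For such pairs we also have $\xi_1>0$ and $\rho(y,z)\le C\xi_1$.

Now suppose $y\not\ll z$. Let $y_s$ move from $y$ along $[yp_1]$, and put $s_*=\inf\{s:y_s\ll z\}$. Lemma 3 gives $s_*\le C\rho(y,z)$, and $\tau(y_{s_*},z)=0$. By Lemma 5(c),
$$F(z)-F(y_s)=\xi+s(Ae_1+o(1)).$$
Letting $s\downarrow s_*$ in (4.3) gives
$$Q(\xi)+2s_*\xi_1+s_*^2=o(|\xi|^2+s_*^2).\tag{4.4}$$
Hence $s_*\le C|\xi|$. The chains $y,y_s,z$ then give $\rho(y,z)\le C|\xi|$. So $F$ is bi-Lipschitz near $x$, and it is open by Proposition 7.

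By openness, every small $\xi$ with $\xi_1=0$ equals $F(z)-F(x)$ for some $z$, and then $x\not\ll z$. By (4.4) and scaling, $Q\le0$ on $\{\xi_1=0\}$. This hyperplane is the $Q$-orthogonal complement of $Ae_1$, and $Q(Ae_1)=1$. Being nondegenerate, $Q$ is Lorentzian.

For $y\ll z$, (4.2) follows from (4.3) and $\xi_1>0$. For $y\not\ll z$ and $\xi\in\mathcal C$, (4.4) gives $Q(\xi)=o(|\xi|^2)$. The remaining case is trivial. ∎

## 5. Proof of Theorem A

**Step 1: dimension.** Let $x,y$ be related points of a box. By Lemma 4 with $\lambda$ small, a neighbourhood of $y$ is a Lipschitz image of a subset of any given neighbourhood of $x$. So if $x$ has a neighbourhood of finite (or zero) $\mathcal H^n$-measure, then so does $y$.

Any two points of a box have a common predecessor in it, and $X$ is connected. Each of these two properties therefore holds everywhere or nowhere. At a regular point the first holds and the second fails. Thus $\mathcal H^n$ is locally finite and positive on nonempty open sets. Topological dimension is at most Hausdorff dimension [HW, Chapter VII], so $n=\dim X$. This proves part 1.

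**Step 2: almost every point is straight.** Fix $a\in V$, and let $E\subset V\cap I^+(a)$ be a compact set of points that are not straight for $a$. For $\frac12\le\lambda<1$, let $E_\lambda$ consist of the points at fraction $\lambda$ along geodesics from $a$ to $E$. These points are straight for $a$. So $E_\lambda$ misses $E$, and it lies within distance $C(1-\lambda)$ of $E$. By Lemma 4 and local finiteness,
$$\mathcal H^n(E)\le C\,\mathcal H^n(E_\lambda)\to0\qquad(\lambda\to1).$$
(Compare [OS, CH].) The non-straight points form a $\sigma$-compact set, which is therefore null.

Fix a countable dense set $D\subset V$. Then almost every $x\in V$ is straight for all points of $D\cap I^-(x)$.

**Step 3: such points are regular.** Let $W\subset V\cap I^-(x)$ be the compact closure of a nonempty open set. Choose $p_1,\dots,p_k\in D\cap W$ whose Gram matrix $A$ at $x$ is invertible, with $k$ maximal. For $a\in D\cap W$ put $b(a)=(\cosh\angle_x(a,p_i))_i$. These vectors are bounded, by Lemmas 1(c) and 2.

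A symmetric matrix of rank $r$ has an invertible principal submatrix of size $r$. Maximality of $k$ therefore gives
$$\cosh\angle_x(a,a')=b(a)^{\mathsf T}A^{-1}b(a')\qquad(a,a'\in D\cap W).$$
Writing $\zeta=b(a)-b(a')$, we obtain $2(\cosh\angle_x(a,a')-1)=-\zeta^{\mathsf T}A^{-1}\zeta$. Hence $\angle_x(a,a')\le C|\zeta|$.

Put $\Lambda(a)=\tau(a,x)b(a)\in\mathbb R^k$. Since $\Lambda^{\mathsf T}A^{-1}\Lambda=\tau(a,x)^2$ is bounded away from zero, both $\tau(a,x)$ and $b(a)$ are Lipschitz functions of $\Lambda(a)$. Lemma 4 gives
$$\rho(a,a')\le C|\Lambda(a)-\Lambda(a')|.$$
So $W$ is a Lipschitz image of a subset of $\mathbb R^k$, and Step 1 forces $k=n$. With Proposition 8, this proves part 2.

**Step 4: volume.** Cover the regular points by countably many charts as in Proposition 8. Call a point $y$ of a chart *good* if it is straight for that chart's $p_1,\dots,p_n$. Almost every point of the chart is good. By Lemma 5(b), the matrix $A(y)$ is continuous on the good points. We take the charts so small that it is uniformly invertible. Proposition 8 then applies at each good point, with the same $F$ and with $Q_y=A(y)^{-1}$.

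At almost every point of an overlap, the transition map is differentiable and the point is good for both charts. By (4.2), the differential preserves the two quadratic forms on an open cone, hence everywhere. So the measures $|\det Q_y|^{1/2}\,d\mathcal L^n$ agree on overlaps. Let $\mathfrak m$ be the resulting measure, extended by zero. It has the same null sets as $\mathcal H^n$, and hence full support.

Let $x$ be good, and let $\alpha,\beta$ be past and future geodesics from $x$. By Lemma 5(a), they have initial velocities in the chart. By (4.2), the sets $r^{-1}\big(F(I(\alpha(r),\beta(r)))-F(x)\big)$ converge in measure to the corresponding Minkowski diamond. This gives the asymptotic formula in part 3. Uniqueness follows from Lebesgue differentiation.

It remains to prove local finiteness, including near points outside the charts. In a box $V$, take $\alpha,\beta$ directed towards $p,q$. Their boosts are bounded, so Lemma 3 gives $B_\rho(x,r)\subset I(\alpha(Cr),\beta(Cr))$ for small $r$. Therefore
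$$\limsup_{r\to0}r^{-n}\,\mathfrak m(B_\rho(x,r))\le C(V)$$
at every good point of $V$. The density theorem [Fe, 2.10.19] gives $\mathfrak m\le C'(V)\mathcal H^n$ on $V$. So $\mathfrak m$ is Radon. ∎

## 6. Two estimates for the action

From now on geodesics have constant speed unless stated otherwise. For $s<t$ and $x\ll y$ put
$$c_{s,t}(x,y)=(t-s)^{1-\mathsf p}\,\tau(x,y)^{\mathsf p}/\mathsf p.$$
By strict concavity, for $r<s<t$ and $x\ll y\ll z$,
$$c_{r,t}(x,z)\ge c_{r,s}(x,y)+c_{s,t}(y,z).\tag{6.1}$$
Equality holds exactly when $x,y,z$ lie at times $r,s,t$ on a geodesic. If $\tau(x,y)=a+\delta$ with $a=L(t-s)$, then
$$c_{s,t}(x,y)=\frac{(t-s)L^{\mathsf p}}{\mathsf p}+L^{\mathsf p-1}\Big(\delta-\frac{(1-\mathsf p)\delta^2}{2a}\Big)+O(|\delta|^3).\tag{6.2}$$

Let $\gamma$ be a geodesic of speed $L$ containing a regular point, possibly as an endpoint, with chart $F$ and form $Q$. By Lemma 5(a) and (4.2), $\gamma$ has a unit future velocity $v$ at this point.

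If geodesics $\gamma^j$ converge pointwise to $\gamma$, then the slopes of $F$ on subsegments of $\gamma^j$ shrinking to this point also tend to $v$. Indeed, Lemma 5(a) compares them with the slope on a fixed short interval.

Define
$$u(\xi)=Q(v,\xi),\qquad d(\xi)=\sqrt{u(\xi)^2-Q(\xi)},$$
$$P=L^{\mathsf p-2}d^2,\qquad G=(1-\mathsf p)L^{\mathsf p-2}u^2+P,\qquad R_h=\frac Gh+\Big(L\operatorname{ct}(Lh)-\frac1h\Big)P.$$
The form $G$ is positive definite. Also $0\le P\le G$ and $\operatorname{tr}(G^{-1}P)=n-1$.

**Lemma 9.** *Let $r<s<t$. Let geodesics $\gamma^j:[r,t]\to V$ converge pointwise to a geodesic $\gamma$ in the box $V$, of speed $L$.*

*(a) Let $\varepsilon_j=\rho(y_j,\gamma^j_s)\to0$ and*
$$D_j=c_{r,t}(\gamma^j_r,\gamma^j_t)-c_{r,s}(\gamma^j_r,y_j)-c_{s,t}(y_j,\gamma^j_t).$$
*Then $D_j=O(\varepsilon_j^2)$. If $\gamma_s$ is regular and $\xi_j=F(y_j)-F(\gamma^j_s)$, then*
$$D_j\le\tfrac12(R_{s-r}+R_{t-s})(\xi_j)+o(\varepsilon_j^2).$$

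*(b) Let $\varepsilon_j=\rho(y_j,\gamma^j_t)\to0$ and*
$$D'_j=c_{r,t}(\gamma^j_r,y_j)-c_{r,s}(\gamma^j_r,\gamma^j_s)-c_{s,t}(\gamma^j_s,y_j).$$
*Then $D'_j\ge\varepsilon_j^2/C$ for large $j$. If $\gamma_t$ is regular and $\xi_j=F(y_j)-F(\gamma^j_t)$, then*
$$D'_j\ge\tfrac12(R_{t-s}-R_{t-r})(\xi_j)-o(\varepsilon_j^2).$$

*Proof.* We drop the index $j$. Let $\eta$ be $\gamma^j$ parametrized by arclength, with $\eta(0)=\gamma^j_s$ in (a) and $\eta(0)=\gamma^j_t$ in (b). The boosts are bounded, and the speeds tend to $L$.

(a) Let $[-a,b]$ be the domain of $\eta$. Define *radar coordinates* $\hat u$ and $\hat d\ge0$ by
$$\hat u-\hat d=\sup\{\lambda:\eta(\lambda)\ll y\},\qquad\hat u+\hat d=\inf\{\lambda:y\ll\eta(\lambda)\}.$$
Both are $O(\varepsilon)$ by Lemma 3. Take $w=\hat u$ in (C). Then $k(\hat u\pm\hat d)=\operatorname{md}\hat d$, so
$$k(\lambda)\le\operatorname{md}\hat d\cdot\operatorname{cs}(\lambda-\hat u)/\operatorname{cs}\hat d\qquad(|\lambda-\hat u|\ge\hat d).$$
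This also holds if $\hat d=0$, since then $y=\eta(\hat u)$. It follows that
$$\tau(\eta(-a),y)\ge a+\hat u-\tfrac12\hat d^2\operatorname{ct}a-O(\varepsilon^3),$$
$$\tau(y,\eta(b))\ge b-\hat u-\tfrac12\hat d^2\operatorname{ct}b-O(\varepsilon^3).$$
By (6.1) and (6.2), with $L_j$ the speed of $\gamma^j$,
$$0\le D\le\tfrac12L_j^{\mathsf p-1}\Big[(1-\mathsf p)\Big(\frac1a+\frac1b\Big)\hat u^2+(\operatorname{ct}a+\operatorname{ct}b)\hat d^2\Big]+O(\varepsilon^3).$$

At a regular point, $F(y)-F(\eta(\lambda))=\xi-\lambda v+o(\varepsilon)$ for $\lambda=O(\varepsilon)$. The two parts of (4.2) then give $\hat u\pm\hat d=u(\xi)\pm d(\xi)+o(\varepsilon)$. This proves (a).

(b) Let $\gamma^j_r=\eta(-b)$ and $\gamma^j_s=\eta(-a)$, so that $a<b$. Put
$$\hat u=\tau(\eta(-a),y)-a,\qquad\lambda_0=\sup\{\lambda\le0:\eta(\lambda)\ll y\},\qquad\ell=\tau(\eta(\lambda_0),y).$$
By §3 these are $O(\varepsilon)$. The reverse triangle inequality gives $\ell\le\hat u-\lambda_0$. Take $w=\hat u$ in (C). Then $k(-a)=0$, and we may define $\hat d\ge0$ by
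$$\hat d^2=2k(\lambda_0)=(\hat u-\lambda_0)^2-\ell^2+O(\varepsilon^4).$$
Inequality (C) at $-b<-a<\lambda_0$ reads
$$k(-b)\le-\frac{\operatorname{sn}(b-a)}{\operatorname{sn}(a+\lambda_0)}\,\frac{\hat d^2}2.$$
Since $\operatorname{sn}(b-a)/(\operatorname{sn}a\operatorname{sn}b)=\operatorname{ct}a-\operatorname{ct}b>0$, we get
$$\tau(\eta(-b),y)\ge b+\hat u+\tfrac12\hat d^2(\operatorname{ct}a-\operatorname{ct}b)-O(\varepsilon^3).$$
By (6.2),
$$D'\ge\tfrac12L_j^{\mathsf p-1}\Big[(1-\mathsf p)\Big(\frac1a-\frac1b\Big)\hat u^2+(\operatorname{ct}a-\operatorname{ct}b)\hat d^2\Big]-O(\varepsilon^3).$$

Passing through $\eta(\lambda_0)$ and using (3.1) gives $\varepsilon\le C(|\lambda_0|+\hat u-\lambda_0)$. Either $\lambda_0=0$, or else $\ell=0$ and $\hat u-\lambda_0\le2\hat d$. In both cases $\varepsilon\le C(|\hat u|+\hat d)$. This proves the first assertion.

Now let $\gamma_t$ be regular. For fixed large $\Lambda$, the reverse triangle inequality through $\eta(-\Lambda\varepsilon)$ and (4.2) give
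$$\hat u\ge|\Lambda\varepsilon v+\xi|_Q-\Lambda\varepsilon-o(\varepsilon)\ge u(\xi)-C\varepsilon/\Lambda-o(\varepsilon).$$
Hence $\hat u\ge u(\xi)-o(\varepsilon)$.

By Lemma 1(d), the geodesics $[\gamma^j_s\,y_j]$ converge pointwise to $\gamma|_{[s,t]}$. We can therefore exchange the roles of $y_j$ and $\gamma^j_t$, and obtain $\hat u=u(\xi)+o(\varepsilon)$. Finally, (4.3) gives
$$\ell^2=(u(\xi)-\lambda_0)^2-d(\xi)^2+o(\varepsilon^2).$$
So $\hat d^2=d(\xi)^2+o(\varepsilon^2)$, which proves (b). ∎

The only properties of regular points used here are (4.2), (4.3) and the convergence of slopes. These are time symmetric, so the time reverse of Lemma 9 also holds.

## 7. Proof of Theorem B

### Step 1. Reduction

Lift $\pi$ to a measure $\Pi$ on geodesics by measurable selection. Let $\Gamma_0$ be the set of timelike geodesics whose endpoint pair lies in $\operatorname{supp}\pi$. Write $e_t(\gamma)=\gamma_t$ and $c(\gamma)=c_{0,1}(\gamma_0,\gamma_1)$.

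Since $\tau$ is continuous and $\ll$ is open, the usual rearrangement argument gives cyclical monotonicity:
$$\sum_ic_{0,1}(\gamma^i_0,\gamma^{i+1}_1)\le\sum_ic(\gamma^i)\tag{7.1}$$
for every finite cycle in $\Gamma_0$ with $\gamma^i_0\ll\gamma^{i+1}_1$ for all $i$.

For $0<t<1$, the map $e_t$ is injective on $\Gamma_0$. Indeed, if $\gamma_t=\eta_t$, then (7.1) forces equality in (6.1). So $\gamma|_{[0,t]}$ followed by $\eta|_{[t,1]}$ is a geodesic, and nonbranching gives $\gamma=\eta$.

By inner regularity, $\Pi$ is concentrated on countably many disjoint compact sets $\Gamma\subset\Gamma_0$ such that:

* $\gamma_0\ll\eta_1$ for all $\gamma,\eta\in\Gamma$;
* all endpoints of geodesics in $\Gamma$ are good points of charts.

Fix one such $\Gamma$.

### Step 2. The excess

Rockafellar's construction gives a function $\psi:\Gamma\to\mathbb R$ with
$$\psi(\eta)-\psi(\gamma)\ge c_{0,1}(\gamma_0,\eta_1)-c(\eta).$$
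Explicitly, $\psi(\eta)$ is the supremum of the sums of right-hand sides along finite chains from a fixed element to $\eta$. It is finite by (7.1).

For $s<t$ and $\eta_s\ll\zeta_t$, define the *excess*
$$E_{s,t}(\eta,\zeta)=\psi(\zeta)+t\,c(\zeta)-\psi(\eta)-s\,c(\eta)-c_{s,t}(\eta_s,\zeta_t).$$
By (6.1), $E_{s,t}\ge E_{0,1}\ge0$. For $r<s<t$ and nearby $\eta,\zeta$, the potentials cancel in the identities
$$E_{r,s}(\zeta,\eta)+E_{s,t}(\eta,\zeta)=D,\qquad E_{s,t}(\eta,\zeta)-E_{r,t}(\eta,\zeta)=D'.\tag{7.2}$$
Here $D$ is the quantity of Lemma 9(a) for the geodesic $\zeta$ and the point $\eta_s$. Similarly, $D'$ is that of Lemma 9(b) for the geodesic $\eta$ and the point $\zeta_t$. In particular,
$$D'\le E_{s,t}(\eta,\zeta)\le D.\tag{7.3}$$

Suppose $\gamma\in\Gamma$ and $\gamma([r,t])$ lies in a box. Lemma 9 and (7.3) give
$$\rho(\eta_t,\zeta_t)\le C\rho(\eta_s,\zeta_s)$$
for all $\eta,\zeta\in\Gamma$ near $\gamma$. This is a version of Mather's shortening estimate. Iterating and reversing time, we find that $e_t\circ e_s^{-1}$ is locally Lipschitz on $e_s(\Gamma)$ for all $s\in(0,1)$ and $t\in[0,1]$.

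### Step 3. Jacobians

Define a measure on $\Gamma$ by $\nu(\Gamma')=\mathfrak m(e_{1/2}\Gamma')$. If $\nu(\Gamma')=0$, then $\mathfrak m(e_0\Gamma')=0$, and so $\Pi(\Gamma')=0$. Thus $\Pi|_\Gamma=f\nu$ for some density $f$.

Let $J_t$ be the Jacobian of $e_t\circ e_{1/2}^{-1}$ with respect to $\mathfrak m$. For $0<t<1$, this map is locally bi-Lipschitz, and the images of different pieces $\Gamma$ are disjoint. The area formula shows that $\mu_t$ is absolutely continuous and that, $\nu$-almost everywhere,
$$\varrho_t(\gamma_t)J_t(\gamma)=f(\gamma)\qquad(0<t<1).\tag{7.4}$$
For $t\in\{0,1\}$ it gives $\Pi(\Gamma')\le\mu_t(e_t\Gamma')\le\int_{\Gamma'}\varrho_t(\gamma_t)J_t\,d\nu$. Hence
$$\varrho_t(\gamma_t)J_t(\gamma)\ge f(\gamma)\qquad(t=0,1).\tag{7.5}$$

Let $S\subset(0,1)$ consist of the rationals and the time at which (1.1) is to be proved. By Step 2 and the theorems of Rademacher and Lebesgue, $\nu$-almost every $\gamma$ has the following properties for all $t\in S\cup\{0,1\}$:

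* $\gamma_t$ is a good point of a chart $F_t$;
* in these charts, $e_t\circ e_{1/2}^{-1}$ is differentiable at $\gamma_{1/2}$ relative to $e_{1/2}\Gamma$, with differential $M_t$;
* if $t\in S$, then $M_t$ is invertible and $\gamma_t$ is a density point of $e_t\Gamma$.

Fix such a $\gamma$, of speed $L$. Let $G_t,P_t$ be the pullbacks by $M_t$ of the forms $G,P$ at $\gamma_t$. They are forms on one fixed $\mathbb R^n$. Since $\det G=(1-\mathsf p)L^{n(\mathsf p-2)}|\det Q|$,
$$J_t=(\det G_t/\det G_{1/2})^{1/2}.\tag{7.6}$$

Say that a sequence $\eta^j\to\gamma$ in $\Gamma$ *represents* $\xi\in\mathbb R^n$ at scale $\varepsilon_j\downarrow0$ if
$$F_{1/2}(\eta^j_{1/2})-F_{1/2}(\gamma_{1/2})=\varepsilon_j\xi+o(\varepsilon_j).$$
Its displacement at time $t$ is then $\varepsilon_jM_t\xi+o(\varepsilon_j)$. By density, every $\xi$ is represented.

### Step 4. Continuity of $G_t$

Let $\eta^j,\zeta^j$ represent $\xi,\xi'$. Let $s<t$ belong to $S\cup\{1\}$ and lie in a short interval about a given time in $(0,1]$. Fix $r$ slightly before that interval. Lemma 9 and (7.3) give
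$$\Big(\frac1{t-s}-C\Big)G_t(\xi'-\xi)-o(1)\le\frac{2E_{s,t}(\eta^j,\zeta^j)}{\varepsilon_j^2}\le\Big(\frac1{t-s}+C\Big)G_s(\xi'-\xi)+o(1),\tag{7.7}$$
with $C$ independent of $s$ and $t$. Hence $G_t\le(1+C'(t-s))G_s$. Time reversal gives the corresponding bound for $G_s$ in terms of $G_t$.

Therefore $G_t$ extends from $S$ to a locally Lipschitz curve of positive definite forms on $(0,1)$. Extend $J_t$ by (7.6). The one-sided estimates at the endpoints give
$$J_0\le\liminf_{t\downarrow0}J_t,\qquad J_1\le\liminf_{t\uparrow1}J_t.\tag{7.8}$$
Put $H_t=G_t^{-1}$.

### Step 5. A sharp lower bound for the excess

Let $s<t$ in $S$ lie in an interval as in Step 4, and let $\eta^j,\zeta^j$ represent $\xi,\xi'$. We claim that
$$\liminf_j\frac{2E_{s,t}(\eta^j,\zeta^j)}{\varepsilon_j^2}\ge\Big(\int_s^tH\Big)^{-1}(\xi'-\xi).\tag{7.9}$$

Pass to a subsequence realizing the lower limit. Let $\beta^j:[s,t]\to X$ be a geodesic from $\eta^j_s$ to $\zeta^j_t$. By Lemma 1(d), $\beta^j\to\gamma|_{[s,t]}$ pointwise. Fix a partition $s=t_0<\dots<t_N=t$ in $S$, of small mesh $h$, and put
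$$\delta_j=\max\Big\{\varepsilon_j,\ \max_{0<i<N}\rho(\beta^j_{t_i},\gamma_{t_i})\Big\}\to0.$$

By density, for $0<i<N$ there are $\eta^{j,i}\in\Gamma$ with $\rho(\eta^{j,i}_{t_i},\beta^j_{t_i})=o(\delta_j)$. Put $\eta^{j,0}=\eta^j$, $\eta^{j,N}=\zeta^j$ and $y_i=\eta^{j,i}_{t_i}$. By Step 2, along a subsequence each $\eta^{j,i}$ represents some $\xi_i$ at scale $\delta_j$, and $\varepsilon_j/\delta_j\to\theta\in[0,1]$. Then $\xi_0=\theta\xi$ and $\xi_N=\theta\xi'$.

Between $y_{i-1}$ and $y_i$, insert the point of $\beta^j$ at time $(t_{i-1}+t_i)/2$ and use (6.1). Then apply the first assertion of Lemma 9(a) to $\beta^j$ at each interior $t_i$. This gives
$$\sum_ic_{t_{i-1},t_i}(y_{i-1},y_i)\ge c_{s,t}(y_0,y_N)-o(\delta_j^2).$$
The potentials telescope, so
$$E_{s,t}(\eta^j,\zeta^j)\ge\sum_iE_{t_{i-1},t_i}(\eta^{j,i-1},\eta^{j,i})-o(\delta_j^2).$$
By (7.7) and the Cauchy–Schwarz inequality,
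$$\begin{aligned}\liminf_j\frac{2E_{s,t}(\eta^j,\zeta^j)}{\delta_j^2}&\ge(1-Ch)\sum_i\frac{G_{t_i}(\xi_i-\xi_{i-1})}{t_i-t_{i-1}}\\&\ge(1-Ch)\,\theta^2\Big(\sum_i(t_i-t_{i-1})H_{t_i}\Big)^{-1}(\xi'-\xi).\end{aligned}$$

Suppose $\theta=0$. Then the left side vanishes, because $E_{s,t}=O(\varepsilon_j^2)$ by (7.7). The first inequality forces every $\xi_i=0$, contradicting the definition of $\delta_j$. So $\theta>0$. Divide by $\theta^2$ and let the mesh tend to zero. This proves (7.9).

### Step 6. The Riccati inequality

Let $\bar H_-$ and $\bar H_+$ be the averages of $H$ over $[s-h,s]$ and $[s,s+h]$. Take $s,h$ rational, with $h$ small. Use the first identity in (7.2) at times $s-h,s,s+h$, with $\zeta=\gamma$ and with $\eta=\eta^j$ representing an arbitrary vector. Bound its left side by (7.9) and its right side by Lemma 9(a). We obtain
$$\bar H_-^{-1}+\bar H_+^{-1}\le2G_s+2\big(Lh\operatorname{ct}(Lh)-1\big)P_s.\tag{7.10}$$
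By continuity, this holds for all $s\in(0,1)$ and all small $h$, locally uniformly. For irrational $s$ we take for $P_s$ a limit of the forms at nearby rational times. We still have $0\le P_s\le G_s$ and $\operatorname{tr}(H_sP_s)=n-1$.

Note that $Lh\operatorname{ct}(Lh)-1=\frac13KL^2h^2+O(h^4)$. The arithmetic–harmonic mean inequality for matrices and (7.10) give
$$\tfrac12(\bar H_-+\bar H_+)\ge(1-Ch^2)H_s.$$
Hence $s\mapsto H_s(\lambda)$ is locally semiconvex for every covector $\lambda$. So $H''$ is a matrix-valued measure with nonnegative singular part, and $H$ has a second-order Taylor expansion almost everywhere.

At such a time $s$, choose a basis with $H_s=I$. Then $\bar H_\pm=I\pm\frac h2H'+\frac{h^2}6H''+o(h^2)$, so
$$\bar H_-^{-1}+\bar H_+^{-1}=2I+h^2\big(\tfrac12H'^2-\tfrac13H''\big)+o(h^2).$$
Comparison with (7.10) gives
$$H''\ge\tfrac32H'^2-2KL^2P_s.$$

Put $\ell=\log J=-\frac12\log\det H+\text{const}$. Then $\ell'=-\frac12\operatorname{tr}H'$, and
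$$\ell''=-\tfrac12\operatorname{tr}(H''-H'^2)\le-\tfrac14\operatorname{tr}(H'^2)+(n-1)KL^2\le-\frac{\ell'^2}n+(n-1)KL^2.$$
The singular part of $\ell''$ is $-\frac12\operatorname{tr}(H^{-1}H''_{\rm sing})\le0$. Consequently, in the sense of distributions on $(0,1)$,
$$(J^{1/n})''\le\kappa L^2J^{1/n}.\tag{7.11}$$

### Step 7. Conclusion

For $\Pi$-almost every $\gamma\in\Gamma$ we have $f(\gamma)>0$, so $J_0,J_1>0$ by (7.5). Sturm comparison, applied to (7.11) with the boundary bounds (7.8), shows that $\mathfrak s>0$ on $(0,L]$ and that
$$J_t^{1/n}\ge\sigma^{(1-t)}(L)J_0^{1/n}+\sigma^{(t)}(L)J_1^{1/n}.$$
Together with (7.4) and (7.5), this is (1.1).

Finally, suppose $\mu_0,\mu_1$ have finite entropy, and put $U_n(\mu)=\exp(-\operatorname{Ent}(\mu|\mathfrak m)/n)$. The function
$$(a,b,L^2)\mapsto\log\big(\sigma^{(1-t)}(L)e^a+\sigma^{(t)}(L)e^b\big)$$
is convex [EKS, Lemma 2.11]. Take logarithms in (1.1), integrate, and apply Jensen's inequality. With $\Theta=\|\tau\|_{L^2(\pi)}$ this gives
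$$U_n(\mu_t)\ge\sigma^{(1-t)}(\Theta)\,U_n(\mu_0)+\sigma^{(t)}(\Theta)\,U_n(\mu_1),$$
where the coefficients are read as limits if $\Theta=\infty$. By (7.11), the corresponding inequality holds on every subinterval of $[0,1]$. This is the condition $\mathsf{TCD}^e_{\mathsf p}(-(n-1)K,n)$ of [CM], in its integrated form. ∎
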